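\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lema}{Lemma}[section]
\newtheorem{theorem}[lema]{Theorem}
\newtheorem{cor}[lema]{Corollary}
\newtheorem{prop}[lema]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lema]{Definition}
\theoremstyle{remark}
\newtheorem{obs}[lema]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\TL}{\operatorname{TL}}
\newcommand{\Comod}{\operatorname{Comod}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
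\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\yd}{{}^K_K\mathcal{YD}}

\begin{document}

\title[Finite quantum groups of a new kind]
{Finite quantum groups not built from pointed and semisimple ones}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a three-dimensional Yetter--Drinfeld module over a semisimple
Hopf algebra whose Nichols algebra has dimension $36$. It is the first member
of an infinite series of finite-dimensional Nichols algebras. We then prove
that no Hopf algebra Morita equivalent to its bosonization has a non-trivial
skew-primitive element. It follows that this bosonization cannot be obtained
from semisimple and pointed Hopf algebras by any sequence of duals, twists,
Morita equivalences and extensions.
\end{abstract}

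\maketitle

\section{Introduction}

Few ways of producing finite-dimensional complex Hopf algebras are known, so
it is unclear what a classification should look like. Andruskiewitsch and
Garc\'\i a \cite{AG2} listed in 2006 the examples then available: group
algebras, pointed Hopf algebras, and what can be derived from them by standard
operations. The finite quantum subgroups studied in \cite{AG1,AG2} are in
general neither pointed nor dual to pointed, but they are extensions of duals
of pointed Hopf algebras and of group algebras. Nichols algebras over groups
are now much better understood \cite{He,HV1,HV2,AHV,AAHLRV}. The list has been
enlarged by semisimple Hopf algebras that are not group-theoretical \cite{Ni},
and by Nichols algebras over group-theoretical \cite{AGM} and over basic
\cite{AA} Hopf algebras. All the non-semisimple Hopf algebras just mentioned
share one feature: some tensor category in their Morita class has a non-split
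extension between two invertible objects. This is the categorical form of a
skew-primitive element. We call it property $(P)$. As far as we know, no
non-semisimple finite-dimensional complex Hopf algebra without it has appeared
in the literature.

\smallbreak Let $\omega=e^{2\pi i/3}$ and let $V$ have basis $v_j$,
$j\in\mathbb Z/3$. Put $Xv_j=v_{j+1}$ and $Zv_j=\omega^jv_j$. The operators
$X\ot Z$ and $Z\ot X$ commute, and their joint eigenspaces are lines. Define
$c\in\End(V\ot V)$ by
\begin{equation}\label{eq:c}
c=-\omega^{1-j^2-l^2}\quad\text{on the line where }
X\ot Z=\omega^j,\ Z\ot X=\omega^l .
\end{equation}

The aim of this paper is to show that \eqref{eq:c} leads to Hopf algebras of a
new kind. In Section \ref{sec:braidings} we prove that $c$ is a braiding,
coming from a Yetter--Drinfeld structure over a finite-dimensional semisimple
Hopf algebra $K$. In Section \ref{sec:nichols} we show that the Nichols
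algebra $\B(V)$ has dimension $36$, with Hilbert series
\begin{equation}\label{eq:hilbert}
(1+t)(1+t+t^2)(1+t+t^2+t^3+t^4+t^5),
\end{equation}
see Theorem \ref{teo:36}. The example is not isolated. For every
$\theta\ge1$ there is a braid-indecomposable sum of $\theta$ copies of
$(V,c)$, again a Yetter--Drinfeld module over a semisimple Hopf algebra, whose
Nichols algebra is finite-dimensional; see Theorem \ref{teo:series}. Our main
result, Theorem \ref{teo:main}, says that
\begin{quote}
\emph{the Hopf algebra $H=\B(V)\#K$ is not semisimple and does not satisfy
$(P)$.}
\end{quote}
Hence $H$ lies outside the smallest class that contains all semisimple and all
pointed Hopf algebras and is closed under duals, twists, Morita equivalence
and extensions. Moreover, there is a non-semisimple \emph{simple} Hopf algebra
outside this class; see Corollary \ref{cor:main}.

\smallbreak Several ingredients come from earlier work. The braiding
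\eqref{eq:c} is a product of two of the Gaussian braidings of Goldschmidt and
Jones \cite{GJ}, see also \cite{RW}. That such a product could live over a
Hopf algebra was suggested by Nikshych's examples \cite{Ni} and by the
description of the centers of Tambara--Yamagami categories in \cite{GNN}. One
may regard $\B(V)$ as a semisimplification of the algebra of quantum
$2\times2$ matrices, and Theorem \ref{teo:series} rests on the decomposition
of $u_q^+(\mathfrak{sl}_n)$ along a Levi subalgebra \cite{Ro,HS1,AA}. A
partial semisimplification is used in \cite{AAHLRV} for the opposite purpose
of proving infinite dimension, and tilting modules are the source of the new
modular categories of \cite{OU}. The use of the Loewy filtration in Section
\ref{sec:morita} follows Mombelli \cite{Mo}.

\subsection{Conventions}\label{conv}
We work over $\CC$ and set $q=-\omega^2=e^{\pi i/3}$. We refer to \cite{HS2}
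for Hopf and Nichols algebras, and to \cite{EGNO} for tensor categories. For a
braided vector space $(V,c)$, we write $c_m$ for $c$ acting on the factors
$m,m+1$ of $V^{\ot k}$. Then $\B^k(V)=V^{\ot k}/\ker\Omega_k$, where the
quantum symmetrizer $\Omega_k$ is the sum of the operators
$c_{m_1}\cdots c_{m_r}$ over one reduced expression of each element of
$\mathbb S_k$. The braiding of Yetter--Drinfeld modules is
$c(x\ot y)=x_{(-1)}\cdot y\ot x_{(0)}$.

\smallbreak We denote by $\Comod E$ the category of finite-dimensional left
comodules over a Hopf algebra $E$. An algebra $A$ in a finite tensor category
$\C$ is \emph{right simple} if it is non-zero and has no right ideals in $\C$
other than $0$ and $A$. We call a tensor category \emph{Morita equivalent} to
$\C$ if, up to reversing its tensor product, it is equivalent to the dual of
$\C$ with respect to an indecomposable exact module category. These duals are
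the categories ${}_A\C_A$ of bimodules over right simple algebras $A$. Indeed,
the internal endomorphism algebra of a simple object is right simple
\cite{EO}, and simple algebras are exact \cite{CST} (for Hopf algebras this
goes back to \cite{Sk}). Two finite-dimensional Hopf algebras are Morita
equivalent if their categories of comodules are. For instance, $E$ is Morita
equivalent to $E^*$, to its twists and to its cocycle deformations.

\section{Braidings from Temperley--Lieb algebras}\label{sec:braidings}

\subsection{Preliminaries}
Let $\TL_k$ be the algebra generated by idempotents $e_1,\dots,e_{k-1}$ with
relations
\[
e_me_{m\pm1}e_m=\tfrac13e_m,\qquad e_me_n=e_ne_m\quad(|m-n|>1).
\]
Since $q/(1+q)^2=1/3$, the elements $T_m=q-(q+1)e_m$ satisfy the braid
relations, and $(T_m-q)(T_m+1)=0$. Thus $\TL_k$ is a quotient of the Hecke
algebra $\He_k$ of $\mathbb S_k$ with parameter $q$. Let $D^\lambda$ be the
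simple head of the Specht module of a $6$-regular partition $\lambda$, with
$T_m$ acting on $D^{(k)}$ by $q$. Call $\lambda=(\lambda_1,\lambda_2)$
\emph{admissible} if $0\le\lambda_1-\lambda_2\le4$, and set
\[
\nu_\lambda=1,\ \sqrt3,\ 2,\ \sqrt3,\ 1\quad\text{for}\quad
\lambda_1-\lambda_2=0,\ 1,\ 2,\ 3,\ 4 .
\]
On a finite-dimensional Hilbert space, $\tr$ is the trace normalized by
$\tr(\id)=1$.

\begin{theorem}\cite{J,We,GW}\label{teo:jones}
Let $\TL_k$ act on a finite-dimensional Hilbert space, each $e_m$ by an
orthogonal projection. Suppose that $\tr(xe_m)=\frac13\tr(x)$ for all $x$ in
the unital algebra generated by $e_1,\dots,e_{m-1}$. Then the image $\J_k$ of
$\TL_k$ is semisimple, and its simple modules are the $D^\lambda$ with
$\lambda$ an admissible partition of $k$. A minimal idempotent belonging to
$D^\lambda$ has trace $3^{-k/2}\nu_\lambda$. The restriction of $D^\lambda$ to
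$\J_{k-1}$ is the sum of the $D^\mu$ with $\mu$ admissible and obtained from
$\lambda$ by removing a box. \qed
\end{theorem}

\begin{obs}\label{obs:five}
The simple $\J_5$-modules are $D^{(4,1)}$ and $D^{(3,2)}$, of dimensions $4$
and $5$. We shall use two consequences.
\begin{enumerate}
\item[$(a)$] No non-zero vector of a $\J_5$-module is killed by all the $e_m$.
As the $e_m$ are conjugate, $e_1$ generates $\J_5$ as a two-sided ideal.
\item[$(b)$] Every non-zero $\J_5$-module contains a non-zero vector killed by
$e_1$ and $e_2$, because both simple modules contain $D^{(3)}$ upon
restriction.
\end{enumerate}
\end{obs}

Let $U=\FF_3^2$, with coordinates $\alpha,\beta$ and symplectic form
$\langle\,,\rangle=\alpha\wedge\beta$. The Weyl operators $W(x)$, $x\in U^k$,
are unitary operators on $(\CC^3)^{\ot k}$, tensor products of those for
$k=1$, such that
\[
W(x)W(y)=\omega^{-\langle x,y\rangle}W(x+y)
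=\omega^{\langle x,y\rangle}W(y)W(x).
\]
They form a basis of $\End((\CC^3)^{\ot k})$, and $\tr W(x)=0$ for $x\ne0$.
The Weil representation $\rho_k$ of $\Sp(U^k)$ on $(\CC^3)^{\ot k}$ is unitary
and satisfies $\rho_k(g)W(x)\rho_k(g)^{-1}=W(gx)$, see \cite{Ge}. For $l\ge2$
the group $\Sp(U^l)$ is perfect. Therefore
\begin{equation}\label{eq:weil}
\rho_k(1\oplus g\oplus1)=\id\ot\rho_l(g)\ot\id,\qquad g\in\Sp(U^l),
\end{equation}
since the two sides differ by a character of $g$.

Let $\G_k$ be the group generated by the image of $\rho_k$ and the roots of
unity. It is a torsion group. It contains every operator of finite order that
permutes the $W(x)$ by conjugation according to an element of $\Sp(U^k)$; for
example, the permutations of the tensor factors. For $x\ne0$ put
\[
e(x)=\tfrac13\big(1+W(x)+W(-x)\big),\qquad T(x)=q-(q+1)e(x).
\]
Then $T(x)$ acts as $-\omega^{-j^2}$ on the eigenspace $W(x)=\omega^j$. It
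follows that $T(x)W(y)T(x)^{-1}=W(y+\langle x,y\rangle x)$, so that
$T(x)\in\G_k$.

\subsection{The braided vector spaces}
Fix $\theta\ge1$. We consider words in the \emph{letters} $1,\dots,\theta$.
There are also \emph{colours} $0,\dots,\theta$, and the letter $a$
\emph{carries} the colours $a-1$ and $a$. The \emph{content} of a word is
$\bd=(d_a)$, where $d_a$ counts the occurrences of $a$. Putting
$d_0=d_{\theta+1}=0$, the number of carriers of the colour $i$ is
$k_i=d_i+d_{i+1}$. Let $V_a=\CC^3$ for every letter $a$, and let
$V_w=V_{a_1}\ot\cdots\ot V_{a_k}$ for $w=a_1\cdots a_k$.

\begin{lema}\label{lema:model}
There are orthogonal projections $e^w_{i,m}\in\End(V_w)$, $0<m<k_i$, and
unitary maps $\Theta_{w',w}:V_w\to V_{w'}$, for $w,w'$ of equal content, with
the following properties.
\begin{enumerate}
\item[$(a)$] For each $i$, the $e^w_{i,m}$ define an action of $\TL_{k_i}$ as
in Theorem \ref{teo:jones}. These actions commute, and
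$\tr(x_0\cdots x_\theta)=\prod_i\tr(x_i)$ for $x_i\in\TL_{k_i}$.
\item[$(b)$] $\Theta_{w'',w'}\Theta_{w',w}=\Theta_{w'',w}$ and
$\Theta_{w',w}\,e^w_{i,m}=e^{w'}_{i,m}\Theta_{w',w}$.
\item[$(c)$] For any words $y,z$ we have
$\id_{V_y}\ot\Theta_{w',w}\ot\id_{V_z}=\Theta_{yw'z,ywz}$ and
$\id_{V_y}\ot e^w_{i,m}\ot\id_{V_z}=e^{ywz}_{i,m+n}$, where $n$ is the number
of carriers of $i$ in $y$.
\item[$(d)$] If $w$ has length $k$, then $\Theta_{w',w}$ and
$T^w_{i,m}=q-(q+1)e^w_{i,m}$ belong to $\G_k$.
\end{enumerate}
\end{lema}

\begin{proof}
For $w=a_1\cdots a_k$, let $P_w$ be the space of sequences $(t^0,\dots,t^k)$
of vectors $t^r=(t^r_0,\dots,t^r_\theta)\in\FF_3^{\theta+1}$ such that
$t^{r-1}_i=t^r_i$ whenever $a_r$ does not carry $i$. Define
$p_w:P_w\to U^k$ as follows. With $a=a_r$, $t=t^{r-1}$ and $t'=t^r$, its
$r$-th component has coordinates
\[
\alpha=\sum_i(t'_i-t_i),\qquad
\beta=\sum_{i\ge a}t_i-\sum_{i<a}t'_i .
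\]
Given $t$, we can choose $t'_{a-1}$ and $t'_a$ so as to obtain any
$(\alpha,\beta)$. Hence $p_w$ is surjective.

Regard the coordinates as linear forms and let
$\phi(t)=\sum_{i<j}t_i\wedge t_j$. Write $x,y,x',y'$ for
$t_{a-1},t_a,t'_{a-1},t'_a$, and $\gamma=\sum_{i>a}t_i-\sum_{i<a-1}t_i$. Then
$\alpha=x'+y'-x-y$, $\beta=y-x'+\gamma$, and
\begin{align*}
\phi(t')-\phi(t)&=\alpha\wedge\gamma+x'\wedge y'-x\wedge y,\\
\alpha\wedge(y-x')&=x'\wedge y'-x\wedge y+x\wedge x'-y\wedge y'.
\end{align*}
Therefore
\begin{equation}\label{eq:site}
\alpha\wedge\beta=\phi(t')-\phi(t)+t_{a-1}\wedge t'_{a-1}-t_a\wedge t'_a .
\end{equation}

If $a_1\cdots a_r$ contains $m$ carriers of $i$, of which $n$ are equal to the
letter $i$, put $s_{i,m}=(-1)^nt^r_i$. This does not depend on the choice of
$r$, and the $s_{i,m}$, $0\le m\le k_i$, are coordinates on $P_w$. Summing
\eqref{eq:site} over $r$, we see that the pull-back of the symplectic form by
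$p_w$ is
\begin{equation}\label{eq:form}
\phi(t^k)-\phi(t^0)+\sum_i\sum_{m=1}^{k_i}s_{i,m-1}\wedge s_{i,m},
\end{equation}
where $t^0_i=s_{i,0}$ and $t^k_i=(-1)^{d_i}s_{i,k_i}$. Use the coordinates
$s_{i,m}$ to identify all the spaces $P_w$ of content $\bd$. The form
\eqref{eq:form} depends only on $\bd$, and its radical is $\ker p_w$. So there
is a unique $g_{w',w}\in\Sp(U^k)$ with $g_{w',w}\,p_w=p_{w'}$. Let
$(x_{i,m})$ be the basis dual to $(s_{i,m})$, and define
\[
\Theta_{w',w}=\rho_k(g_{w',w}),\qquad
e^w_{i,m}=e(p_w(x_{i,m})),\quad 0<m<k_i .
\]

Call $x_{i,m}$ \emph{interior} if $0<m<k_i$. By \eqref{eq:form}, two interior
vectors pair to $\pm1$ if they have the same colour and consecutive indices,
and to $0$ otherwise. Since $e(x)W(y)e(x)=0$ when $\langle x,y\rangle\ne0$, we
obtain commuting actions of the algebras $\TL_{k_i}$. Suppose that a linear
combination $z$ of interior vectors lies in the radical. Pairing it with
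$x_{i,0},x_{i,1},\dots$ gives $s_{i,1}(z)=0$, $s_{i,2}(z)=0,\dots$, so $z=0$.
Thus the images of the interior vectors are linearly independent. As the
non-trivial Weyl operators are traceless, the assertions on traces in $(a)$
follow. Parts $(b)$ and $(d)$ hold by construction.

Finally, $t^r$ is expressed in the coordinates $s_{i,m}$ by a formula that
depends only on the content of $a_1\cdots a_r$. Hence the identification of
$P_{ywz}$ with $P_{yw'z}$ leaves unchanged the vectors $t^r$ that are not
strictly inside $w$, and on the segment corresponding to $w$ it is the
identification of $P_w$ with $P_{w'}$. Thus
$g_{yw'z,ywz}=1\oplus g_{w',w}\oplus1$, and \eqref{eq:weil} gives the first
part of $(c)$. The second part holds because the extension by zero of an
interior vector $x_{i,m}\in P_w$ is $\pm x_{i,m+n}\in P_{ywz}$.
\end{proof}

\begin{definition}\label{def:braiding}
Let $V^{(\theta)}=V_1\oplus\dots\oplus V_\theta$. We define $c$ on
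$V_a\ot V_b$ by
\[
c=q^{\delta_{ab}}\,\Theta_{ba,ab}\prod_i\big(q^{-1}T^{ab}_{i,1}\big),
\]
the product being taken over the colours $i$ carried by both $a$ and $b$.
\end{definition}

Identify all the $V_w$ of content $\bd$ with one space $Y$ by means of
$\Theta$. It is a module over $\TL_\bd:=\bigotimes_i\TL_{k_i}$, and
$\bigoplus_wV_w=\bigoplus_w w\ot Y$. By Lemma \ref{lema:model},
\begin{equation}\label{eq:universal}
c_r(w\ot y)=q^{\delta_{a_r,a_{r+1}}}\ \overline w\ot
\prod_i\big(q^{-1}T_{i,m_i}\big)\,y .
\end{equation}
Here $\overline w$ is $w$ with $a_r$ and $a_{r+1}$ interchanged, $i$ runs over
the colours carried by both of them, and $m_i$ is the number of carriers of
$i$ in $a_1\cdots a_r$.

\begin{lema}\label{lema:braiding}
The map $c$ is a unitary braiding. Its restriction to each $V_a\ot V_a$ is
given by \eqref{eq:c} in a suitable basis.
\end{lema}

\begin{proof}
Apply $c_1c_2c_1$ and $c_2c_1c_2$ to a word of length three, using
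\eqref{eq:universal}. The scalars and the resulting words agree. A colour $i$
with three carriers contributes $T_{i,1}T_{i,2}T_{i,1}$ and
$T_{i,2}T_{i,1}T_{i,2}$, which are equal. A colour with two carriers
contributes $T_{i,1}$ to both sides. Thus $c$ is a braiding, and it is a
product of unitary maps.

Put $R=W(1,-1)$ and $S=W(1,0)$. These have order $3$ and $RS=\omega SR$, so
$R=X$ and $S=Z^{-1}$ in a suitable basis. For $w=aa$, the Weyl operators of
$p_w(x_{a-1,1})$ and $p_w(x_{a,1})$ are $R\ot S^{-1}=X\ot Z$ and
$S^{-1}\ot R=Z\ot X$. On their joint eigenspaces
$c=q^{-1}T_{a-1,1}T_{a,1}$ acts by $q^{-1}\omega^{-j^2-l^2}$, and
$q^{-1}=-\omega$.
\end{proof}

\subsection{Realization over a semisimple Hopf algebra}

\begin{prop}\label{prop:K}
There is a finite-dimensional semisimple Hopf algebra $K=K^{(\theta)}$ such
that the $V_a$ are Yetter--Drinfeld modules over $K$ and the braiding of
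$V^{(\theta)}$ is $c$.
\end{prop}

\begin{proof}
Write $V=V^{(\theta)}$ and let $(v_j)$ be a union of orthonormal bases of the
$V_a$. Consider the free algebra on symbols $t_{jl}$, a bialgebra with
$\Delta(t_{jl})=\sum_rt_{jr}\ot t_{rl}$. Let it act on $V$ by
$c(v_j\ot y)=\sum_lt_{jl}\cdot y\ot v_l$. Its action on $V^{\ot k}$ is then
given by
\begin{equation}\label{eq:action}
c_k\cdots c_1(v_j\ot y)=\sum_lt_{jl}\cdot y\ot v_l,\qquad y\in V^{\ot k},
\end{equation}
and each $V_w$ is a submodule. The annihilator of
$\bigoplus_{k\ge0}V^{\ot k}$ is a bi-ideal. Let $K$ be the quotient bialgebra.
In $K$ we have $t_{jl}=0$ unless $v_j$ and $v_l$ lie in the same $V_a$.

The maps $\Theta_{w',w}$ and $e^w_{i,m}$ are $K$-linear. Indeed, by
\eqref{eq:universal}, the map $c_k\cdots c_1:V_b\ot V_w\to V_w\ot V_b$ becomes
\[
\text{(scalar)}\cdot\prod_{i\in\{b-1,b\}}T_{i,k_i}\cdots T_{i,1},
\]
which depends only on $b$ and the content of $w$; and
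$T_n\cdots T_1e_{m+1}=e_mT_n\cdots T_1$ for $0<m<n$. In particular $c$ is
$K$-linear.

\smallbreak\emph{The modules $V_w$ are semisimple.} Let $K_w$ be the image of
$K$ in $\End(V_w)$, and let $E_{lj}\in\End(V)$ be the matrix units. By
\eqref{eq:action}, $\mathbf t=\sum E_{lj}\ot t_{jl}$ is a unitary element of
$\End(V)\ot K_w$. Its inverse lies in this finite-dimensional algebra, so the
adjoint of each $t_{jl}$ lies in $K_w$. Thus $K_w$ is closed under adjoints.

\smallbreak\emph{They have finitely many simple constituents in all.} The
image $\xi_a\subset V_{aa}$ of $e_{a-1,1}e_{a,1}$ is a one-dimensional
submodule. The map $c_2c_1:V_b\ot\xi_a\to\xi_a\ot V_b$ defines an operator on
$V_b$. It has finite order, being a restriction of the composite of $c_2c_1$
with a permutation of the factors, which is an element of $\G_3$. So the
character $\xi_a$ sends $(t_{jl})$ to a matrix of finite order. Hence there is
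$N>0$ such that $\xi_a^{\ot N}$ is the trivial module for every $a$.

Apply Remark \ref{obs:five} $(a)$ to the two commuting actions of $\J_5$ on
$V_a^{\ot5}$. It shows that $V_a^{\ot5}$ is a quotient of a sum of copies of
$\xi_a\ot V_a^{\ot3}$. Moreover
$V_w\simeq V_1^{\ot d_1}\ot\cdots\ot V_\theta^{\ot d_\theta}$ via $\Theta$.
Thus every simple constituent of $V_w$ occurs in one of the finitely many
modules $\bigotimes_a(\xi_a^{\ot r_a}\ot V_a^{\ot n_a})$ with $r_a<N$ and
$n_a\le4$. As $K$ acts faithfully on $\bigoplus_wV_w$, it is
finite-dimensional and semisimple.

\smallbreak\emph{$K$ is a Hopf algebra.} The matrix $\mathbf t$ is
multiplicative for $K^{\mathrm{cop}}$. It is invertible over $K$, because it
is invertible on a faithful module. The same then holds for its tensor powers.
Finitely many of these define a convolution invertible surjective coalgebra
map $C\to K^{\mathrm{cop}}$, with $C$ a finite sum of matrix coalgebras. Since
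$\Hom(K^{\mathrm{cop}},K)$ is a subalgebra of the finite-dimensional
convolution algebra $\Hom(C,K)$, the identity map is convolution invertible.
So $K^{\mathrm{cop}}$ is a Hopf algebra. Its antipode is bijective by finite
dimension, and hence $K$ is a Hopf algebra.

\smallbreak Finally, let $K$ coact on $V$ by $v_j\mapsto\sum_lt_{jl}\ot v_l$.
The Yetter--Drinfeld condition can be tested on the faithful family of modules
$V^{\ot k}$. There it states that the maps \eqref{eq:action} are $K$-linear,
which we know.
\end{proof}

By the theorem of Larson and Radford, $K$ is also cosemisimple.

\section{The Nichols algebras}\label{sec:nichols}

\subsection{A Nichols algebra of dimension 36}
Let $\theta=1$ and $V=V_1$. We write $e_m,T_m$ for the operators of colour $0$
on $V^{\ot k}$, and $e'_m,T'_m$ for those of colour $1$. Thus
$c_m=q^{-1}T_mT'_m$.

\begin{theorem}\label{teo:36}
The Hilbert series of $\B(V)$ is \eqref{eq:hilbert}. In particular,
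$\dim\B(V)=36$.
\end{theorem}

\begin{proof}
By Theorem \ref{teo:jones} and Lemma \ref{lema:model} $(a)$, as a module over
$\He_k\ot\He_k$,
\[
V^{\ot k}\simeq\bigoplus_{\lambda,\mu}
(D^\lambda\ot D^\mu)^{\oplus\nu_\lambda\nu_\mu},
\]
where $\lambda$ and $\mu$ run over the admissible partitions of $k$. The
quantum symmetrizer is
\[
\Omega_k=\sum_{\sigma\in\mathbb S_k}q^{-\ell(\sigma)}T_\sigma\ot T_\sigma .
\]

The algebra $\He_k$ is symmetric, with dual bases $(T_\sigma)$ and
$(q^{-\ell(\sigma)}T_{\sigma^{-1}})$. Its simple modules are self-dual with
respect to the anti-automorphism $T_\sigma\mapsto T_{\sigma^{-1}}$, see
\cite{Ma}. We may therefore identify $D^\lambda\ot D^\mu$ with
$\Hom_\CC(D^\mu,D^\lambda)$ in such a way that $\Omega_k$ becomes the
averaging operator
\[
f\longmapsto\sum_\sigma q^{-\ell(\sigma)}T_\sigma f\,T_{\sigma^{-1}} .
\]
By the Schur relations \cite[\S7.2]{GP}, this operator is zero if
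$\lambda\ne\mu$. If $\lambda=\mu$, it sends $f$ to
$\kappa_\lambda\tr(f)\id$, and the scalar $\kappa_\lambda$ is non-zero if and
only if $D^\lambda$ is projective. Since $q$ has order $6$, the module
$D^\lambda$ is projective if and only if $\lambda$ is a $6$-core, that is, has
no hook length divisible by $6$; see \cite[Ch.~5]{Ma}. Hence
\[
\dim\B^k(V)=\sum\nu_\lambda^2,
\]
summed over the admissible $6$-cores $\lambda$ of size $k$.

If $\lambda$ is admissible and $\lambda_1\ge5$, then $\lambda_2\ge1$. The hook
lengths in the first row are $1,\dots,\lambda_1+1$, with
$\lambda_1-\lambda_2+1\le5$ omitted. So they include $6$. If $\lambda_1\le4$,
all hook lengths are at most $5$. The admissible $6$-cores are thus the
partitions with $4\ge\lambda_1\ge\lambda_2\ge0$. The dimensions in degrees
$0,\dots,8$ are
\[
1,\quad3,\quad4+1,\quad3+3,\quad1+4+1,\quad3+3,\quad4+1,\quad3,\quad1,
\]
and these are the coefficients of \eqref{eq:hilbert}.
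\end{proof}

\begin{obs}
Replace $T'_m$ by $-q{T'_m}^{-1}$, which amounts to replacing the eigenvalues
in \eqref{eq:c} by $-\omega^{l^2-j^2}$. The same proof then pairs $\lambda$
with its transpose and yields the dimensions $1,3,4,3,1$. These are the
dimensions of the Fomin--Kirillov algebra attached to $\mathbb S_3$.
\end{obs}

A non-zero Yetter--Drinfeld module over a finite group always contains a
vector $x\ne0$ with $c(x\ot x)\in\CC\,x\ot x$. Then $x^{\ot k}$ is a common
eigenvector of the $c_m$ for every $k$. The next lemma shows that $V$ behaves
differently, and it is the key to Section \ref{sec:morita}.

\begin{lema}\label{lema:noeigen}
The operators $c_1,\dots,c_4$ have no common eigenvector in $V^{\ot5}$.
\end{lema}

\begin{proof}
Let $y\ne0$ be a common eigenvector. By the braid relations all the $c_m$ have
the same eigenvalue on $y$, which is $q$, $q^{-1}$ or $-1$. In the first case
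$e_my=0$ for all $m$, against Remark \ref{obs:five} $(a)$. In the second case
$e_my=y$ for all $m$, against $e_1e_2e_1=\frac13e_1$.

In the third case $e_my=f_my$ for all $m$, where $f_m=1-e'_m$. Let $\J$ and
$\J'$ be the algebras generated by the $e_m$ and by the $e'_m$. Since they
commute,
\[
e_{m_1}\cdots e_{m_r}y=f_{m_r}\cdots f_{m_1}y .
\]
Hence $\J y=\J'y$, and $f_1f_2f_1-\frac13f_1$ kills $y$. This element commutes
with $\J$, so it kills all of $\J'y$. But by Remark \ref{obs:five} $(b)$ there
is a non-zero vector in $\J'y$ fixed by $f_1$ and $f_2$, a contradiction.
\end{proof}

\subsection{An infinite series}

\begin{theorem}\label{teo:series}
The Nichols algebra $\B(V^{(\theta)})$ is finite-dimensional for every
$\theta\ge1$. Moreover, for $a\ne b$, the restriction of $c^2$ to $V_a\ot V_b$
is the identity if and only if $|a-b|>1$.
\end{theorem}

\begin{proof}
For $|a-b|=1$, the map $c^2$ has eigenvalues $1$ and $q^{-2}$ on $V_a\ot V_b$.
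For $|a-b|>1$ it is the identity. This proves the second claim.

Formula \eqref{eq:universal} makes sense for any $\TL_\bd$-module $Y$. The
quantum symmetrizer in content $\bd$ is therefore the action of a matrix
$\Omega_\bd$, indexed by the words of content $\bd$, whose entries lie in
$\TL_\bd$ and do not depend on $Y$. It suffices to show that $\Omega_\bd=0$
for all but finitely many $\bd$. We check this on a faithful module.

Let $v=e^{\pi i/6}$, so that $v^2=q$. Let $Q$ be the braided vector space of
diagonal type with matrix $(v^{a_{rs}})$, where $(a_{rs})$ is the Cartan
matrix of type $A_{2\theta+1}$. Then $\B(Q)$ is finite-dimensional \cite{He}.
Denote its generators, in the order of the Dynkin diagram, by
$y_0,x_1,y_1,\dots,x_\theta,y_\theta$, and let $Q'$ be the span of the $y_i$.
By \cite[Prop.~8.6]{HS1}, the algebra of $\B(Q')$-coinvariants of $\B(Q)$ is
the Nichols algebra of
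\[
M=\bigoplus_aM_a,\qquad M_a=\ad\B(Q')(x_a),
\]
regarded as a Yetter--Drinfeld module over the bosonization of $\B(Q')$. In
particular, $\B(M)$ is finite-dimensional.

As usual \cite{Ro,AA}, $M$ is a weight module over the quantized Levi
subalgebra attached to the $y_i$, and its braiding is given by the $R$-matrix
of that subalgebra. The vertices $y_i$ are pairwise non-adjacent, so there are
$\theta+1$ commuting copies of $U_v(\mathfrak{sl}_2)$. The module $M_a$ has
basis $(\ad y_{a-1})^j(\ad y_a)^lx_a$, with $j,l\in\{0,1\}$. It is the tensor
product $\CC^2\ot\CC^2$ of the natural modules of the copies $a-1$ and $a$,
and it is trivial for the other copies. On $M_a\ot M_b$, the $R$-matrix is a
scalar times the product of the $R$-matrices of the copies that act
non-trivially on both factors. The braiding that such a copy defines on
$\CC^2\ot\CC^2$ is a multiple of $T_1$, for the standard action of $\TL_k$ on
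$(\CC^2)^{\ot k}$. Indeed, for two adjacent generators $x,y$ and
$z=(\ad y)x$, one has
\[
c(x\ot x)=q\,x\ot x,\qquad c(x\ot z)=v\,z\ot x,\qquad
c(z\ot x)=v\,x\ot z+(q-1)\,z\ot x .
\]
The remaining scalar is determined by
$c(x_a\ot x_b)=q^{\delta_{ab}}x_b\ot x_a$.

After sorting the factors $\CC^2$ by colour, the braid group action on the
tensor powers of $M$ is thus given by \eqref{eq:universal} with
$Y=\bigotimes_i(\CC^2)^{\ot k_i}$. The action of $\TL_k$ on $(\CC^2)^{\ot k}$
is faithful \cite{GW}, so this $Y$ is a faithful $\TL_\bd$-module. Since
$\B(M)$ is finite-dimensional, $\Omega_\bd=0$ for all but finitely many $\bd$.
\end{proof}

\section{A Morita class without skew-primitive elements}\label{sec:morita}

\subsection{The property $(P)$}

\begin{definition}
A finite-dimensional Hopf algebra $E$ satisfies $(P)$ if there are a tensor
category $\D$ Morita equivalent to $\Comod E$ and an invertible object
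$L\in\D$ such that $\Ext^1_\D(L,\mathbf1)\ne0$.
\end{definition}

By definition, $(P)$ depends only on the Morita class of $E$. It holds if $E$
has a non-trivial skew-primitive element, that is, one outside the span of the
group-like elements.

\begin{lema}\label{lema:P}
Let $E$ be a finite-dimensional Hopf algebra.
\begin{enumerate}
\item[$(a)$] If a Hopf subalgebra or a Hopf algebra quotient of $E$ satisfies
$(P)$, then so does $E$.
\item[$(b)$] If $E$ is not semisimple and its coradical is a group-theoretical
Hopf subalgebra, then $E$ satisfies $(P)$. This applies in particular when $E$
is pointed and not semisimple.
\end{enumerate}
\end{lema}

\begin{proof}
Let $E'\subset E$ be a Hopf subalgebra, $\C'=\Comod E'$ and $\C=\Comod E$. A
right simple algebra $A$ in $\C'$ is right simple in $\C$, and ${}_A\C'_A$ is
a full tensor subcategory of ${}_A\C_A$. This proves $(a)$ for subalgebras.
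The case of quotients follows by duality.

For $(b)$, let $E'$ be the coradical and choose $A$ such that all simple
objects of ${}_A\C'_A$ are invertible. The socle of an object of ${}_A\C_A$,
taken as a comodule, is a sub-bimodule. So the simple objects of ${}_A\C_A$
lie in ${}_A\C'_A$ and are invertible. As ${}_A\C_A$ is not semisimple, two of
them have a non-split extension. Tensoring with an inverse gives $(P)$.
\end{proof}

\subsection{Right simple algebras}
\emph{For the rest of the paper, $\theta=1$, $V=V_1$, $K$ is as in Proposition
\ref{prop:K}, and $H=\B(V)\#K$.}

\smallbreak Put $\C=\Comod H$ and $\C_0=\Comod K$. The coradical filtration of
$H$ is $H_k=\bigoplus_{j\le k}\B^j(V)\#K$. Thus $\C_0$ is the subcategory of
semisimple objects of $\C$, and the injective hull of $Y\in\C_0$ is
$H\square_KY\simeq\B(V)\ot Y$.

A comodule $(M,\delta)$ has the Loewy filtration
$M_k=\delta^{-1}(H_k\ot M)$, where $M_0$ is the socle. For $m\in M_k$, the
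component of $\delta(m)$ in $(\B^k(V)\#K)\ot M$ lies in
$(\B^k(V)\#K)\square_KM_0$. It vanishes exactly when $m\in M_{k-1}$. Applying
the counit of $K$, we obtain an injective $K$-colinear graded map
\begin{equation}\label{eq:gr}
\iota_M:\gr M\longrightarrow\B(V)\ot M_0 ,
\end{equation}
cf.~\cite{Mo}. If $A$ is an algebra in $\C$, then $A_jA_k\subset A_{j+k}$, and
$\iota_A$ is an algebra map for the product
\[
(x\ot a)(y\ot b)=x(a_{(-1)}\cdot y)\ot a_{(0)}b .
\]
If $M$ is an $A$-bimodule in $\C$, then $\iota_M$ is $A_0$-bilinear for the
actions given by the same formula.

\smallbreak Fix a right simple algebra $A$ in $\C$, and let
$\F={}_{A_0}(\C_0)_{A_0}$. For $Y\in\yd$ we write $F(Y)=Y\ot A_0\in\F$, with
the bimodule structure just described.

\begin{lema}\label{lema:simple}
The category $\F$ is a fusion category, and $F(V)$ is a simple object of
Frobenius--Perron dimension $3$.
\end{lema}

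\begin{proof}
If $I\subset A$ is a non-zero subcomodule, then $IA=A$, so $I$ is not
nilpotent. By Linchenko's theorem \cite{Li}, the Jacobson radical of a
finite-dimensional module algebra over a complex semisimple Hopf algebra is a
submodule. Hence the radical of $A_0$ is a subcomodule, and it must be zero.
By Maschke's theorem for smash products, the category $(\C_0)_{A_0}$ is
semisimple. An idempotent endomorphism of its object $A_0$ is left
multiplication by a coinvariant idempotent $\epsilon$. Then $\epsilon A$ is a
right ideal of $A$ in $\C$, so $\epsilon$ is $0$ or $1$. Thus $A_0$ is right
simple in $\C_0$, and $\F$ is a fusion category \cite{ENO}.

By \cite{Sc}, the functor $F$ is the composite of a braided equivalence
$\yd=\mathcal Z(\C_0)\simeq\mathcal Z(\F)$ with the forgetful functor. In
particular, it is a faithful tensor functor, and $F(V)$ has dimension $3$.
Moreover, $F(V)$ has a half-braiding $\sigma_Y:Y\ot F(V)\to F(V)\ot Y$,
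natural in $Y\in\F$, with $\sigma_{F(V)}=F(c)$.

Suppose that $F(V)$ has an invertible subobject $L$. Since $L$ is invertible,
there is an automorphism $\varphi$ of the non-zero space $\Hom(L,F(V))$ such
that $\sigma_L(\id_L\ot f)=\varphi(f)\ot\id_L$. Let $f$ be an eigenvector of
$\varphi$, with eigenvalue $\zeta$. By naturality,
\[
F(c)(f\ot f)=(\id\ot f)\,\sigma_L\,(\id_L\ot f)=\zeta\,f\ot f .
\]
So $f^{\ot5}\ne0$ is a common eigenvector of $F(c_1),\dots,F(c_4)$. As $F$ is
faithful, the subalgebra of $\End(V^{\ot5})$ generated by the $c_m$ has a
one-dimensional representation. This subalgebra is semisimple, because $c$ is
unitary. Hence that representation occurs in $V^{\ot5}$, which contradicts
Lemma \ref{lema:noeigen}.

Thus no simple summand of $F(V)$ is invertible. A Frobenius--Perron dimension
smaller than $2$ has the form $2\cos(\pi/n)$, see \cite[\S3.3]{EGNO}. So each
summand has dimension $\sqrt2$ or at least $(1+\sqrt5)/2$. Two or more such
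numbers cannot add up to $3$. Therefore $F(V)$ is simple.
\end{proof}

Since $\F$ is semisimple, the multiplication of $A_0$ has a section in $\F$.
Let $Y$ be a right $A_0$-module in $\C_0$ and $N$ a left $A_0$-module in $\C$.
Then $Y\ot_{A_0}N$ is naturally a direct summand of the comodule $Y\ot N$. The
socle of the latter is $Y\ot N_0$, because $\C_0$ is closed under tensor
products and duals. Hence
\begin{equation}\label{eq:socle}
(Y\ot_{A_0}N)_0=Y\ot_{A_0}N_0 .
\end{equation}

\begin{lema}\label{lema:dichotomy}
If $A\ne A_0$, then the following hold.
\begin{enumerate}
\item[$(a)$] $A_1/A_0\simeq F(V)$ in $\F$, the algebra $A$ is generated by
$A_1$, and $A$ is an injective comodule.
\item[$(b)$] For every right $A$-module $M$ in $\C$, the multiplication
$M_0\ot_{A_0}A\to M$ is bijective.
\end{enumerate}
\end{lema}

\begin{proof}
$(a)$ The map $\iota_A$ embeds $A_1/A_0\ne0$ in $F(V)$. By Lemma
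\ref{lema:simple} it is onto in degree one. Since $\B(V)\ot A_0$ is generated
in degrees $0$ and $1$, the map $\iota_A$ is an isomorphism of algebras. Thus
$A$ is generated by $A_1$. Also, $A$ has the same dimension as the injective
hull of its socle, so it is injective.

$(b)$ The comodule $M_0\ot_{A_0}A$ is a direct summand of $M_0\ot A$, hence it
is injective. By \eqref{eq:socle} its socle is $M_0$. So the multiplication
map is injective. Its image is an injective subcomodule of $M$ that contains
the socle, and therefore it equals $M$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{teo:main}
The finite-dimensional Hopf algebra $H=\B(V)\#K$ is not semisimple and does
not satisfy $(P)$. In particular, no Hopf algebra Morita equivalent to $H$ has
a non-trivial skew-primitive element.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:K} and Theorem \ref{teo:36}, $H$ is
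finite-dimensional. It has the non-zero nilpotent ideal $\B(V)^+\#K$. Let $A$
be a right simple algebra in $\C$, and let
\begin{equation}\label{eq:extension}
0\to A\to M\to L\to0
\end{equation}
be an exact sequence in ${}_A\C_A$ with $L$ invertible. We have to prove that
it splits.

\smallbreak Assume first that $A=A_0$. The socle of a bimodule is then a
sub-bimodule. Hence the simple objects $L$ and $L^{-1}$ lie in $\F$, and $M_0$
is either $M$ or $A$. If $M_0=A$, then $\iota_M$ embeds $L=M_1/M_0$ in $F(V)$,
against Lemma \ref{lema:simple}. So $M$ lies in the semisimple category $\F$,
and \eqref{eq:extension} splits.

\smallbreak Assume now that $A\ne A_0$. Let $L'$ be the inverse of $L$. By
Lemma \ref{lema:dichotomy} $(b)$,
\[
A\simeq L\ot_AL'\simeq L_0\ot_{A_0}L' .
\]
Taking socles, \eqref{eq:socle} gives $A_0\simeq L_0\ot_{A_0}L'_0$. Thus $L_0$
is invertible in $\F$.

Since $A$ is an injective comodule, the sequence
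$0\to A_0\to M_0\to L_0\to0$ is exact. It splits in $\F$, say $M_0=A_0\oplus N$
with $N\simeq L_0$. By Lemma \ref{lema:dichotomy} $(b)$ we have
$M=A\oplus NA$, as $(A_0,A)$-bimodules in $\C$. Let $p:M\to A$ be the
projection, and consider the $A_0$-bilinear comodule map
\[
A_1\ot_{A_0}N\longrightarrow A,\qquad a\ot n\longmapsto p(an).
\]
It vanishes on $A_0\ot_{A_0}N$, so it factors through
\[
(A_1/A_0)\ot_{A_0}N\simeq F(V)\ot_{A_0}L_0 .
\]
This is a semisimple comodule, so the image lies in $A_0$. We obtain a
morphism in $\F$ from $F(V)\ot_{A_0}L_0$ to the unit object. By Lemma
\ref{lema:simple} its source is simple of dimension $3$. Hence the morphism is
zero, that is, $A_1N\subset NA$. Since $A_1$ generates $A$, it follows that
$NA$ is a sub-bimodule of $M$. It is a complement to $A$, and
\eqref{eq:extension} splits.
\end{proof}

\begin{cor}\label{cor:main}
Let $\mathcal K$ be the smallest class of finite-dimensional Hopf algebras
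that is closed under Morita equivalence and under extensions, and that
contains all semisimple Hopf algebras and all Hopf algebras whose coradical is
a group-theoretical Hopf subalgebra. Then $H\notin\mathcal K$. Moreover, there
is a non-semisimple Hopf algebra outside $\mathcal K$ that has no non-trivial
proper normal Hopf subalgebras.
\end{cor}

\begin{proof}
An extension of two semisimple Hopf algebras is semisimple. By Lemma
\ref{lema:P}, the class of Hopf algebras that are semisimple or satisfy $(P)$
is therefore closed under extensions. It is closed under Morita equivalence
and contains the generators of $\mathcal K$. So it contains $\mathcal K$, and
$H\notin\mathcal K$ by Theorem \ref{teo:main}.

Let $E$ be of minimal dimension among the non-semisimple Hopf algebras that do
not satisfy $(P)$. Then $E\notin\mathcal K$. If $E$ were a non-trivial
extension, one of the two factors would be non-semisimple. That factor would
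satisfy $(P)$ by minimality, and so would $E$ by Lemma \ref{lema:P} $(a)$.
\end{proof}

\begin{obs}
$(a)$ The class $\mathcal K$ is closed under duals, twists and cocycle
deformations. It contains the pointed Hopf algebras, their duals, and the
finite-dimensional quantum subgroups of \cite{AG1,AG2}.

\smallbreak $(b)$ The standard operations listed in \cite{AG2} also include
passing to Hopf subalgebras and quotients. The classes named in $(a)$ have all
their Hopf subalgebras and quotients in $\mathcal K$ when they are pointed or
dual to pointed, and the quantum subgroups are closed under quotients. We do
not prove that $\mathcal K$ itself is closed under these two operations.

\smallbreak $(c)$ By Lemma \ref{lema:P} $(b)$ and Theorem \ref{teo:main}, the
braided vector space \eqref{eq:c} cannot be realized over a group-theoretical
Hopf algebra. Indeed, the proof of Theorem \ref{teo:main} applies to any
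finite-dimensional semisimple Hopf algebra over which it is realized. The same
then holds for every $V^{(\theta)}$, since it contains $V_1$ as a
Yetter--Drinfeld submodule in any realization that respects its summands.

\smallbreak $(d)$ We have not computed $\dim\B(V^{(\theta)})$ for $\theta>1$.
The proof of Theorem \ref{teo:series} suggests the value
$36^{\theta(\theta+1)/2}$.
\end{obs}

\end{document}
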